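\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,url,hyperref}
\usepackage[top=30mm,right=30mm,bottom=30mm,left=20mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}[theorem]{Theorem}
\newtheorem{theor}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}

\newcommand{\AAA}{\mathsf{A}}
\newcommand{\SSS}{\mathsf{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\cyc}{\operatorname{cyc}}
\renewcommand{\setminus}{\smallsetminus}

\numberwithin{equation}{section}

\begin{document}

\title{Products of conjugacy classes and generation of alternating groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for large $n$, any conjugacy classes $C_1,\ldots,C_r$ of $\AAA_n$ whose indices add up to at least $2n+4$ contain elements which have product $1$ and generate $\AAA_n$. There is a similar statement for $\SSS_n$. A sum of at least $2n-2$ is necessary, and $2n+2$ is not always sufficient.
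\end{abstract}

\maketitle

\section{Introduction}

For $x$ in the symmetric group $\SSS_n$, let $\cyc(x)$ be the number of cycles of $x$, fixed points included, and let $\ind(x)=n-\cyc(x)$ be its \emph{index}. We use the same notation for conjugacy classes and partitions. If $x_1\cdots x_r=1$ and the $x_i$ generate a transitive group, then
\begin{equation}
\label{RH}
\ind(x_1)+\cdots+\ind(x_r)=2n-2+2g
\end{equation}
for an integer $g\ge 0$. This is Ree's inequality \cite{Ree}, a form of the Riemann--Hurwitz formula. For any tuple of classes or partitions, we call the number $g$ defined by \eqref{RH} its \emph{genus}.

Since Gleason's observation that every even permutation is a product of two $n$-cycles \cite{Husemoller}, much work has gone into solving $x_1\cdots x_r=1$ in prescribed conjugacy classes; see, for instance, \cite{Bertram,Boccara,LS}. Larsen and Tiep \cite{LT} treated the \emph{split} classes of $\AAA_n$, meaning those which are not classes of $\SSS_n$. Dona \cite{Dona} showed that any three classes of size at least $|\AAA_n|^{1-\delta}$, for a small $\delta>0$, have product $\AAA_n$. Keller, Lifshitz, Marmor, and Sheinfeld \cite{KLMS} showed that the square of one such class contains $\AAA_n\setminus\{1\}$. To ask for a transitive solution is the Hurwitz existence problem. Edmonds, Kulkarni, and Stong \cite{EKS} solved it when the indices add up to at least $3(n-1)$, and Song, Wen, and Zhang \cite{SWZ} have recently solved it in prime degree.

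In this paper we ask for a solution which generates the whole group. This is the condition needed to construct quotients of Fuchsian groups, where it is known for special classes \cite{Conder,Everitt,LiS}. It is also the case which remains in the description of the ramification of indecomposable covers of fixed genus and large degree, the other monodromy groups having been dealt with by Neftin and Zieve \cite{NZ}. We show that Ree's necessary condition is very nearly sufficient, with no restriction on the classes.

\begin{theor}
\label{Main}
There exists an absolute constant $N$ with the following property. Let $n\ge N$, let $G$ be $\AAA_n$ or $\SSS_n$, and let $C_1,\ldots,C_r$ be conjugacy classes of $G$ such that $\sum_i\ind(C_i)$ is even and at least $2n+4$. Then there exist $x_i\in C_i$ such that
$$x_1\cdots x_r=1\quad\mbox{and}\quad \langle x_1,\ldots,x_r\rangle\supseteq \AAA_n.$$
\end{theor}

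By the Riemann existence theorem, it follows that every ramification type over $\PP^1$ of degree $n\ge N$ and genus at least $3$ is that of a cover with monodromy group $\AAA_n$ or $\SSS_n$. We do not compute $N$. The bound on the genus is best possible.

\begin{theor}
\label{Sharp}
For every even $n\ge 6$ there are four conjugacy classes of $\SSS_n$, whose indices add up to $2n+2$, for which the conclusion of Theorem~\ref{Main} fails. If $4\mid n$, they are classes of $\AAA_n$.
\end{theor}

We record two consequences of Theorem~\ref{Main}. The first supplements \cite[Theorem~3]{LT}, and the second supplements \cite{Dona}.

\begin{theor}
\label{Covering}
Let $n\ge N$, let $C$ and $D$ be conjugacy classes of $\AAA_n$, and let $z\in\AAA_n$. If $\cyc(C)+\cyc(D)+\cyc(z)\le n-4$, then $z=xy$ for some $x\in C$ and $y\in D$ which generate $\AAA_n$. In particular, this holds if $C$ and $D$ are split and $z$ moves at least $4\sqrt n+8$ points.
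\end{theor}

\begin{theor}
\label{Normal}
For every $\epsilon>0$ and all sufficiently large $n$, if $W_1,W_2,W_3$ are normal subsets of $\AAA_n$ with $|W_1||W_2||W_3|\ge|\AAA_n|^{2+\epsilon}$, then $\AAA_n$ is generated by elements $x_i\in W_i$ with $x_1x_2x_3=1$. The number $2$ cannot be replaced by a smaller one.
\end{theor}

The proof uses no character estimates. We choose a prime $p$ slightly smaller than $n$ and build a cover of the $p$-adic projective line in which $p$ of the $n$ sheets reduce to the Frobenius map. Its monodromy group then contains a $p$-cycle, so it contains $\AAA_n$ by Jordan's theorem. The idea of constructing covers from their bad reduction is taken from Wewers \cite{Wewers} and from \cite{SWZ}, where $n=p$. The new work consists in attaching the other $n-p$ sheets, in choosing them and $p$ so that genus $3$ suffices, and in controlling the split classes. The classification of finite simple groups enters only through the reference to \cite{Jones} in Lemma~\ref{Two cycles}.

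\section{Logarithmic differentials}

Throughout, $p$ is an odd prime. A \emph{list} is a finite multiset of integers, whose elements are regarded as distinguishable. We say a list $R$ is \emph{almost positive} if either all its elements are positive, or one of them is $-1$ and the others are at least $2$. No non-empty sublist then has sum $0$, so in each ordering of $R$ the partial sums are distinct. For a uniformly random ordering, therefore,
\begin{equation}
\label{LYM}
\Pr(d\mbox{ is a partial sum})=\sum_{S\subseteq R,\ \sum S=d}\binom{|R|}{|S|}^{-1}.
\end{equation}
For $d<\sum R$, we define the related quantity
$$P(R,d):=\sum_{S\subseteq R,\ \sum S=d}\binom{|R|-1}{|S|}^{-1}.$$
A list $E$ of integers prime to $p$, with sum $p$, is \emph{admissible} if either its elements are all positive, or $E=R\cup\{-d\}$, where $1\le d\le p-2$, $R$ is almost positive, and $P(R,d)\ne1$.

For positive lists, the next lemma is due to Henrio \cite{Henrio}. Related existence and counting results can be found in \cite{BWZ,CP,FR}.

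\begin{lem}
\label{Forms}
If $E=\{e_0,\ldots,e_h\}$ is admissible and $h<p$, then there exist distinct $a_0,\ldots,a_h\in\Fbar$ and $c\in\Fbar^\times$ such that
$$\sum_{j=0}^h\frac{e_j}{z-a_j}=\frac{c}{\prod_{j=0}^h(z-a_j)}.$$
\end{lem}

\begin{proof}
If $E$ is not positive, let $e_0=-d$. Put $a_0=0$. Expanding at infinity, we see that the numerator of the left hand side is constant if and only if
\begin{equation}
\label{Moments}
\sum_{j=1}^h e_ja_j^m=0\qquad(1\le m\le h-1).
\end{equation}
These equations define a non-empty subscheme of $\PP^{h-1}$. It suffices to find a point of it at which $a_0,\ldots,a_h$ are distinct, since $c\neq 0$ is then automatic. Suppose there is none.

Given a solution, group together the indices $j$ with the same value of $a_j$. There are at least $2$ and at most $h$ groups, so by Vandermonde's determinant the $e_j$ in each group have sum divisible by $p$. This is impossible if $E$ is positive. Otherwise, sublists of $R$ have sums in $[-1,2p-1]$. Hence there are exactly two groups, $B=\{0\}\cup S$ and $T$, where $S$ and $T$ index complementary sublists of $R$ with sums $d$ and $p$. So the scheme is finite, with one point for each such $S$.

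We compute the multiplicity of this point, normalizing one $a_j$ with $j\in T$ to be $1$. Write $\Pi_B=\prod_{j\in B}(z-a_j)$ and $\sum_{j\in B}e_j/(z-a_j)=\Lambda_B/\Pi_B$, so $\deg\Lambda_B\le|B|-2$, and likewise for $T$. Over the local ring of the point, \eqref{Moments} says that $\Lambda_B\Pi_T+\Lambda_T\Pi_B$ is a constant $c$. Thus $\Lambda_B$ is $c$ times the inverse of $\Pi_T$ modulo $\Pi_B$. The coefficient of $z^{|B|-1}$ in that inverse is a unit, because it reduces to the corresponding coefficient $\pm\binom{h-1}{|S|}$ of $(z-1)^{-|T|}$. It follows that $c=0$. So \eqref{Moments} is locally equivalent to $\Lambda_B=\Lambda_T=0$, that is, to
$$\sum_{j\in S}e_ja_j^m=0\quad(1\le m\le|S|),\qquad \sum_{j\in T}e_j(a_j-1)^m=0\quad(1\le m\le|T|-1).$$
These are homogeneous systems in disjoint sets of $|S|$ and $|T|-1$ variables, with an isolated zero. The multiplicity is therefore $|S|!\,(h-1-|S|)!$. B\'ezout's theorem now gives $P(R,d)=1$, a contradiction.
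\end{proof}

We need to verify admissibility both for bounded $d$ and for large $d$.

\begin{lem}
\label{Short}
Fix positive integers $d$ and $m$ with $m\nmid d$, and fix $c>0$. If $R$ is almost positive, at least $c|R|$ of its elements equal $m$, and $|R|$ is sufficiently large, then $P(R,d)<1$.
\end{lem}

\begin{proof}
Let $h=|R|$. With probability at least $(c/2)^{d+2}$, a random ordering begins with $d+2$ copies of $m$, and then $d$ is not a partial sum. A sublist with sum $d$ has at most $d+2$ elements, so \eqref{LYM} gives
\[P(R,d)\le\frac h{h-d-2}\bigl(1-(c/2)^{d+2}\bigr)<1.\qedhere\]
\end{proof}

For a partition $\lambda\vdash n$, let $R^0(\lambda)$ be the list of its parts. Let $R^1(\lambda)$ be obtained from it by deleting a part $1$ if there is one, and by adjoining $-1$ if there is not. For $\nu\in\{0,1\}$, we say $p$ is \emph{bad for $(\lambda,\nu)$} if $P(R^\nu(\lambda),n-\nu-p)=1$. Given $\epsilon>0$, let $\cP$ be the set of primes $p$ such that
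$$\epsilon n\le n-p\le2\epsilon n\quad\mbox{and}\quad p\not\equiv2\lfloor n/2\rfloor\pmod 3.$$
The prime number theorem for arithmetic progressions gives $|\cP|\ge(1/2-o(1))\epsilon n/\log n$.

\begin{lem}
\label{Long}
There is an absolute constant $C_0$ with the following property. Fix $0<\epsilon<1/C_0$ and $\nu\in\{0,1\}$. Let $\lambda\vdash n$ run through a sequence with $n\to\infty$, along which the largest part $M$ is either $o(n)$ or always at least $3\epsilon n$. Suppose at least $\frac3{10}|\cP|$ primes in $\cP$ are bad for $(\lambda,\nu)$. Then the following hold for large $n$.
\begin{enumerate}[\rm(i)]
\item $\lambda$ has at least $\epsilon n/C_0$ parts.
\item If $n-\nu$ is even, then either $\ind(\lambda)\le C_0\epsilon n$, or $\lambda=(M,1^{n-M})$ with $n-M\ge\epsilon n-1$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $K=\epsilon n$ and $R=R^\nu(\lambda)=\{e_1,\ldots,e_h\}$. Let $A\subseteq[K-1,2K]$ be the set of numbers $d=n-\nu-p$ with $p\in\cP$ bad and $p\neq M$. Then $|A|\ge K/(7\log n)$. The constants $c$ and $C_1$ below, and all implied constants, are absolute.

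By the upper bound sieve \cite[Corollary~3.14]{MV}, an interval of length $K$ contains $O\bigl(\frac t{\varphi(t)}K/\log^2K\bigr)$ pairs of primes with a given difference $t\geq 1$. As $\sum_{t\le K}(t/\varphi(t))^2=O(K)$, the Cauchy--Schwarz inequality gives $|A-A|\ge cK$ with $c>0$. In particular, $q:=\gcd(A)$ is at most $3/c$. Moreover,
\begin{equation}
\label{gcd}
q=1\quad\mbox{if $n-\nu$ is even.}
\end{equation}
Indeed, the elements of $A$ are then prime to $6$. A prime factor $q'\ge5$ of $q$ would confine the bad primes other than $M$ to one class modulo $q'$, and such a class contains at most $(1/4+o(1))|\cP|$ elements of $\cP$.

\smallskip
Suppose first that $M\ge3\epsilon n$, and let $R'=R\setminus\{M\}$ and $d\in A$. No sublist with sum $d$ contains $M$. So by \eqref{LYM}, the equation $P(R,d)=1$ says that $d$ is a partial sum of every ordering of $R'$. Note that $\sum R'\ne d$, since $p\ne M$. If $-1\in R'$, then by placing it last and then first, we find that $d$ and $d+1$ are partial sums of one ordering of the other elements. This is impossible, as those are all at least $2$. So $R'$ is positive. Take a sublist with sum $d$, an element $a$ in it, and an element $b$ outside it. Order $R'$ so that the sublist comes first, ends with $a$, and is followed by $b$. Exchanging $a$ and $b$ destroys the partial sum $d$ unless $a=b$. Hence all elements of $R'$ equal one integer, which divides every $d\in A$ and so divides $q$. With \eqref{gcd}, this gives (i) and (ii).

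\smallskip
Now suppose $M=o(n)$. For each $j$, order $R\setminus\{e_j\}$ at random and extend it periodically in both directions. Let $B_j\subseteq\ZZ$ be the resulting two-sided set of partial sums, which has period $w_j=\sum R-e_j=n-o(n)$. Put $\rho_j(t)=\Pr(t\in B_j)$. For $2\le t\le2K$, this is the probability that $t$ is a partial sum of the ordering itself. The random ordering is invariant under cyclic shifts, so if $\bar B_j$ is the image of $B_j$ in $\ZZ/w_j\ZZ$, then
$$1-\rho_j(t)=\frac{\mathbb E\,|(\bar B_j+t)\setminus\bar B_j|}{h-1}.$$
This is an even, subadditive function of $t$, and hence so is
$$\Delta(t):=\sum_{e_j>0}e_j(1-\rho_j(t)).$$
For $d\in A$, the complement of a sublist with sum $d$ has sum $p$. By \eqref{LYM}, therefore,
$$\sum_j e_j\rho_j(d)=\sum_{\sum S=d}\ \sum_{j\notin S}e_j\binom{h-1}{|S|}^{-1}=pP(R,d)=p.$$
As $\sum_je_j=p+d$, we obtain $\Delta(d)\le d+1\le3K$.

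Let $L=\max A$. The image of $A\cup(-A)\cup(A-A)$ in $q\ZZ/L\ZZ$ is a symmetric generating set containing $0$, of density at least $c/6$. So every element of this group is a sum of at most $18/c$ of its members. Since $L\in A$, every multiple $t$ of $q$ in $[1,L]$ is a signed sum of at most $C_1$ elements of $A$, and thus $\Delta(t)\le3C_1K$. Averaging, we find $j$ with
\begin{equation}
\label{Many}
\mathbb E\,|B_j\cap[1,L]|\ge(1-4C_1\epsilon)L/q.
\end{equation}

On the other hand, $|B_j\cap[1,L]|\le\tau$, where $\tau$ is the first time the partial sum exceeds $L+1$. The mean of the elements not yet used is a martingale. By optional stopping and Jensen's inequality,
$$\frac{w_j}{h-1}\ge\mathbb E\,\frac{w_j-L-1-M}{h-1-\tau}\ge\frac{w_j-L-1-M}{h-1-\mathbb E\tau}.$$
Hence $\mathbb E\tau\le h(L+1+M)/w_j=(1+o(1))hL/n$. Comparison with \eqref{Many} gives $h\ge(1-5C_1\epsilon)n/q$. With \eqref{gcd}, this again gives (i) and (ii).
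\end{proof}

\section{Explicit covers}

Let $n=p+k$ with $3\le k\le p-2$, and let $\lambda_1,\lambda_2,\lambda_3\vdash n$. A \emph{pattern} for these partitions is a triple $y_1,y_2,y_3\in\SSS_k$ with product $1$, in which some cycles are \emph{marked}, such that for each $i$:
\begin{enumerate}[\rm(1)]
\item the lengths of the unmarked cycles of $y_i$ form a sublist of $\lambda_i$;
\item the list $E_i$, consisting of the remaining parts of $\lambda_i$ and the negatives of the lengths of the marked cycles of $y_i$, is admissible.
\end{enumerate}
The triple need not be transitive. For each orbit $\Omega$, let $g(\Omega)$ be the genus of the restriction to $\Omega$, and let $a(\Omega)$ be the number of marked cycles in $\Omega$. The \emph{cost} of the pattern is
$$\sum_\Omega\bigl(g(\Omega)+\max(a(\Omega),1)-1\bigr).$$

\begin{thm}
\label{Construction}
Suppose the genus $g$ of $(\lambda_1,\lambda_2,\lambda_3)$ is an integer and there is a pattern of cost at most $g$. Then there exist $x_i\in\SSS_n$ of cycle type $\lambda_i$ with $x_1x_2x_3=1$ and $\langle x_1,x_2,x_3\rangle\supseteq\AAA_n$.

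If, moreover, the $\lambda_i$ are types of even permutations, and each of $y_2$ and $y_3$ has a cycle of even length, then the $x_i$ can be taken in any given $\AAA_n$-classes of these types.
\end{thm}

Here is the plan. Away from a few $p$-adic discs, our cover will be the disjoint union of the degree $k$ cover given by the pattern and a degree $p$ cover reducing to Frobenius. Over the discs, we join the two by means of the functions in Lemma~\ref{Forms}. For this to be possible, the pieces must agree over an annulus at the edge of each disc.

We work with analytic curves over $\CC_p$ in the sense of \cite{Berkovich}. We fix a field isomorphism $\CC_p\cong\CC$ and let $\cO\subset\CC_p$ be the ring of Witt vectors of $\Fbar$. For $h\ge1$ prime to $p$, consider the open annuli
$$\mathcal A_h=\{1<|z|<|p|^{-1/h}\},\qquad \mathcal B_h=\{1<|x|<|p|^{-p/h}\}.$$
A function $f=\sum c_iz^i$ on an annulus is \emph{small} if $|f|_r:=\max|c_i|r^i<1$ for all radii $r$ in question. An automorphism is \emph{direct} if it has the form $z\mapsto cz(1+a)$, with $|c|=1$ and $a$ small. We say $f$ on $\mathcal A_h$ has \emph{type $h$} if $f/z^p-1$ and $z^{h+1-p}f'-c$ are small for some constant $c$ with $|c|=1$. Such an $f$ is a finite \'etale map $\mathcal A_h\to\mathcal B_h$ of degree $p$.

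The next lemma is a version of the binomial normal form of Brezner and Temkin \cite[\S4]{BT}. We prove the statement we need.

\begin{lem}
\label{Annulus}
If $f$ has type $h$, then $\psi\circ f\circ\phi=z^p+z^{p-h}$ for some direct automorphisms $\phi$ of $\mathcal A_h$ and $\psi$ of $\mathcal B_h$.
\end{lem}

\begin{proof}
After rescaling $z$ and $x$ by units, we may assume $c=p-h$. Write $f=z^p(1+z^{-h}+E)$ and $E=E_0+E_1$, where $E_0$ collects the terms with exponent divisible by $p$. At radius $r$, put $\delta=r^{-h}$, so $|p|<\delta<1$. The hypothesis implies
$$\eta:=\max\bigl(|E_0|_r,\ |E_1|_r/\delta\bigr)<1.$$
We will use the estimate $|u(z(1+a))-u(z)|_r\le|u|_r|a|_r$, valid for small $a$.

First compose $f$ with the inverse of $x\mapsto x(1+E_0(x^{1/p}))$. By the estimate, the new $E$ satisfies $|E|_r\le\eta\delta$. Next substitute $z(1+a)$ for $z$, where $a=\sum a_iz^i:=-z^hE/(p-h)$, so that $|a|_r\le\eta$. We have
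$$z^{-h}(1+a)^{p-h}+(1+a)^pE(z(1+a))=z^{-h}$$
up to an error of norm at most $\eta^2\delta$. Also, $(1+a)^p=1+\sum a_i^pz^{ip}$ up to an error of norm at most $|p|\eta$. The two steps together therefore replace $\eta$ by a number at most $\eta\max(\eta,|p|/\delta)$.

On iterating, $\eta$ tends to $0$ geometrically, and locally uniformly in $r$. Each change of coordinate differs from the identity by a relative amount at most $\eta$, so the compositions converge to the required $\phi$ and $\psi$.
\end{proof}

We next construct the $p$ inseparable sheets. The polynomial $J$ below is of the hypergeometric kind familiar from the theory of deformation data; cf.\ \cite{BW}.

\begin{lem}
\label{Central}
Let $h_0,h_1,h_\infty\ge1$ and $\gamma\ge0$ be integers with $h_0+h_1+h_\infty+2\gamma=p-1$. There is a set $\Sigma$ of $\gamma+3$ residue classes of $\PP^1$, including $0,1,\infty$, an open set $U\subset\PP^1$ obtained by deleting a closed disc from each of them, and a connected finite \'etale cover $V\to U$ of degree $p$, with the following property. Put $h_s=p+1$ for $s\neq0,1,\infty$. For each $s\in\Sigma$, a coordinate on the class $s$ identifies $U\cap s$ with $\mathcal B_{h_s}$, and over this annulus the cover is a map of type $h_s$.
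\end{lem}

\begin{proof}
Put $a=p-1-h_0$ and $b=p-1-h_1$. The equation
$$y(y-1)J''-\bigl(a(y-1)+by\bigr)J'+\gamma(a+b+1-\gamma)J=0$$
has a unique monic solution $J=\sum c_iy^i$ of degree $\gamma$, given by
$$(\gamma-i)(p+h_\infty+\gamma-i)\,c_i=(i+1)(i-a)\,c_{i+1}\qquad(0\le i<\gamma).$$
All four factors here are prime to $p$. So $J\in\ZZ_p[y]$ and $J(0)$ is a unit, and by symmetry so is $J(1)$. The reduction of $J$ has no root of multiplicity $\mu\ge2$, since the differential equation would give $p\mid\mu(\mu-1)$. Thus $J$ has roots $s_1,\ldots,s_\gamma\in\cO$, and $0,1,s_1,\ldots,s_\gamma$ are distinct modulo $p$.

Let $u=y^a(y-1)^b/J^2$. The differential equation says that the residue of $u$ at each $s_j$ vanishes. The polynomial part of $u$ is monic of degree $p-1+h_\infty<2p-1$. So $u$ has an antiderivative
$$\frac\omega p\,y^p+H(y),\qquad H=H_0+\sum_{j=1}^\gamma\frac{b_j}{y-s_j},$$
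where $\omega\in\cO$, $b_j\in\cO^\times$, and $H_0\in\cO[y]$ has degree $p+h_\infty$ and unit leading coefficient.

We claim that $\omega$ is a unit. If not, the reductions satisfy $\bar H'=\bar u$. Choose $\alpha,\beta\in\Fbar$ so that $\bar H+\alpha+\beta y^p$ vanishes at $0$ and $1$. As $a,b<p$, it vanishes there to orders at least $a+1$ and $b+1$. It is then a non-constant function with at least $a+b+2=p+h_\infty+2\gamma+1$ zeros but only $p+h_\infty+\gamma$ poles, which is absurd.

Set $F=y^p+pH/\omega$, so $F'=pu/\omega$. Let $s\in\{0,1,s_1,\ldots,s_\gamma\}$, let $h$ be $h_0$, $h_1$, or $p+1$ accordingly, and put $t=y-s$. Since $u$ has order $p-1-h$ at $s$, with unit leading coefficient, we have
$$F-\kappa_s=t^p\bigl(1+pt^{-h}v(t)\bigr),\qquad v\in\cO[[t]]^\times,$$
for a constant $\kappa_s\equiv s^p\pmod p$. At infinity, with $t=1/y$ and $h=h_\infty$, we have $1/F=t^p(1+pt^{-h}v(t))^{-1}$ for another such $v$. Put $t=\pi z$, where $\pi^h=p$. Then $(F-\kappa_s)/\pi^p$, respectively $1/(\pi^pF)$, has type $h$ on $\mathcal A_h=\{|\pi|<|t|<1\}$.

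Let $V$ be the complement of the $\gamma+3$ discs $|t|\le|\pi|$. Let $U$ be the complement of the corresponding discs of radius $|\pi|^p$ about the $\kappa_s$ and $\infty$. Outside the special residue classes, $F$ reduces to $y^p$. Together with the description on the annuli, this shows that $F\colon V\to U$ is finite of degree $p$. It is \'etale because $u$ has no zero on $V$.
\end{proof}

We are now ready to prove Theorem~\ref{Construction}.

\begin{proof}
Associate the indices $i=1,2,3$ with the points $s=0,1,\infty$, and put $h_s=|E_i|-1\ge1$. If $y_i$ has $a_i$ marked cycles, then $h_s=\cyc(\lambda_i)-\cyc(y_i)+2a_i-1$. By \eqref{RH},
$$h_0+h_1+h_\infty=p-1-2\gamma,\qquad\gamma:=g-\sum_\Omega\bigl(g(\Omega)+a(\Omega)-1\bigr).$$
The hypothesis on the cost says exactly that $\gamma$ is at least the number of orbits with no marked cycle. In particular, $\gamma\ge0$ and $h_0,h_1,h_\infty<p$. Let $V\to U$ be given by Lemma~\ref{Central}.

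Let $Z\to\PP^1$ be the possibly disconnected cover with monodromy $(y_1,y_2,y_3)$, branched at most over the centers of the deleted discs in the classes $0,1,\infty$. As $k<p$, its monodromy group has order prime to $p$, so it has good reduction \cite[Exp.~XIII]{SGA}. Over each annulus $U\cap s$, it is therefore a disjoint union of Kummer covers $t\mapsto t^m$. The degrees $m$ are the cycle lengths of $y_i$ if $s\in\{0,1,\infty\}$, and are all $1$ otherwise. We will extend the degree $n$ cover $V\sqcup Z|_U$ of $U$ over new discs.

\smallskip
Fix $s\in\Sigma$, write $h=h_s$, and let $X_s$ be the open disc $|x|<|p|^{-p/h}$. If $s\in\{0,1,\infty\}$, apply Lemma~\ref{Forms} to $E_i$, lift the points $a_j$ to $\cO$, and put $f=\prod(z-a_j)^{e_j}$. Then
$$\frac{f'}f=\frac{c+p\Lambda(z)}{\prod(z-a_j)},\qquad c\in\cO^\times,\quad\Lambda\in\cO[z],\quad\deg\Lambda\le h.$$
For the other $s$, put $f=z^p+z^{-1}$, so $z^2f'=pz^{p+1}-1$. In both cases we read off the following facts.

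The set $f^{-1}(X_s)$ is the disc $|z|<|p|^{-1/h}$ with a closed disc removed around each finite pole of $f$, so it is connected. On it, $f$ is ramified only at its multiple zeros. The preimage of $\mathcal B_h\subset X_s$ consists of $\mathcal A_h$, on which $f$ has type $h$, together with one Kummer cover of degree $m$ for each finite pole of order $m$.

For $s\in\{0,1,\infty\}$, let $Y_s\to X_s$ be the disjoint union of $f^{-1}(X_s)$ and one disc, mapping by $t\mapsto t^m$, for each unmarked $m$-cycle of $y_i$. Its ramification type over $x=0$ is $\lambda_i$. For the other $s$, let $Y_s$ be the disjoint union of $f^{-1}(X_s)$ and $k-1$ copies of $X_s$. This cover is \'etale.

\smallskip
Over $\mathcal B_h$, each of $Y_s$ and $V\sqcup Z|_U$ consists of a map of type $h$ and some Kummer covers, and the degrees of the latter agree. By Lemma~\ref{Annulus}, the maps of type $h$ are isomorphic over a direct automorphism of $\mathcal B_h$. A direct automorphism lifts to every Kummer cover of degree prime to $p$. So we can glue the $X_s$ to $U$ and the $Y_s$ to $V\sqcup Z|_U$, obtaining a finite map $Y\to X$ of degree $n$.

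In doing so, we match the finite poles of $f$ with the marked cycles when $s\in\{0,1,\infty\}$. For each of the other $\gamma$ values of $s$, the simple pole of $f$ can be matched with any sheet of $Z$. We use these to reach every component of $Z$ which has no marked cycle. Then $Y$ is connected.

The curve $X$ arises from $\PP^1$ by replacing finitely many residue classes by other open discs. It is smooth and proper, hence algebraic \cite{FM}. The complement of the Gauss point is still a disjoint union of open discs, so $X\cong\PP^1$. By GAGA, $Y\to X$ is a connected algebraic cover with ramification types $\lambda_1,\lambda_2,\lambda_3$ and no other ramification. This gives a transitive triple $x_1,x_2,x_3$ with product $1$.

Over $U$ the cover has the connected component $V$, of degree $p$. So the monodromy group has a subgroup with an orbit of length $p$, and hence an element of order $p$. As $p>n/2$, this element is a $p$-cycle and the group is primitive. As $p\le n-3$, it contains $\AAA_n$ by Jordan's theorem \cite[Theorem~3.3E]{DM}.

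\smallskip
Finally, suppose the $\lambda_i$ are types of even permutations. An \emph{orientation} of an unramified fiber is an ordering of it up to even permutations. The orientations form a double cover of the complement of the branch points. It is trivial, since the monodromy group is $\AAA_n$. A section of it assigns to each branch point the $\AAA_n$-class of the canonical generator of inertia, and this class depends only on the cover and the section near that point.

If $y_i$ has a cycle of even length, alter the gluing over the corresponding annulus by a generator of the deck group of a Kummer component of even degree. This changes neither $X$, nor the covers of $U$ and of the discs, nor the connectedness of $Y$. It changes the identification of fibers over that annulus by an odd permutation. A section for the new cover is therefore obtained by reversing the old one over the one disc concerned. So the class of $x_i$ is replaced by its conjugate under an odd permutation, and the other two classes are unchanged. Doing this for $i=2$ or $3$, and conjugating the whole triple in $\SSS_n$, we obtain every choice of classes.
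\end{proof}

\section{Triples of classes}

We say a tuple of classes is \emph{generating} if it satisfies the conclusion of Theorem~\ref{Main}. This does not depend on the order of the classes, as $xy=y(y^{-1}xy)$. If at most one class is split, it is enough to find permutations of the right cycle types, since we can conjugate them simultaneously in $\SSS_n$. A split class has cycles of distinct odd lengths, and so has at most $\sqrt n$ cycles. We call $(m,1^{n-m})$ a \emph{hook}.

We will use the following result of Boccara \cite{Boccara}; see also \cite[\S1]{SX}.

\begin{thm}[Boccara]
\label{Boccara}
Let $\alpha,\beta,\theta\vdash n$, where $\theta$ is a hook other than $(1^n)$. Suppose the genus of the triple is a positive integer, or that it is $0$ and the parts of $\alpha$ and $\beta$ together have no common factor. Then there is a transitive triple with product $1$ and these cycle types.
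\end{thm}

One family of triples has to be treated by hand.

\begin{lem}
\label{Two cycles}
Let $\lambda_1=(n-f_1,1^{f_1})$ and $\lambda_2=(n-f_2,1^{f_2})$ with $f_1,f_2\ge3$. If $(\lambda_1,\lambda_2,\lambda_3)$ has integer genus $g\ge1$, then every triple of classes of these types is generating.
\end{lem}

\begin{proof}
Let $s=n-f_1-f_2=\cyc(\lambda_3)+2g$. Shrink the parts of $\lambda_3$, keeping them positive, to a partition of $s$. It has index $2g$, so by Gleason's theorem it is the type of a product $\bar x\bar y$ of two $s$-cycles on $I=\{1,\ldots,s\}$. We let permutations act on the right and take $\bar x=(1,2,\ldots,s)$.

Choose integers $c_i\ge0$ whose sum over each cycle of $\bar x\bar y$ is the amount by which the corresponding part was shrunk. Thus $\sum c_i=f_1+f_2$. Write $c_i=a_i+b_i$ with $a_i,b_i\geq 0$, $\sum a_i=f_2$, and $\sum b_i=f_1$, in such a way that for some $i_0$,
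\begin{equation}
\label{Greedy}
a_i=0\ \mbox{ for }i>i_0,\qquad b_i=0\ \mbox{ for }i<i_0.
\end{equation}
For each $i$, insert $a_i$ new points into $\bar x$ after $i$, and $b_i$ other new points into $\bar y$ after $i\bar x$. The resulting cycles $x$ and $y$ have types $\lambda_1$ and $\lambda_2$. In $xy$, the $c_i$ new points are inserted after $i$, so $xy$ has type $\lambda_3$.

The group $\langle x,y\rangle$ is transitive. Suppose it has a non-trivial system of blocks. If $x$ stabilized a block meeting its support, that block would contain the whole support. It would then contain both a fixed point and a moved point of $y$, and hence all $n$ points. So the support of $x$ is a union of blocks. The same holds for $y$, and therefore for the intersection $I$ of the supports. The blocks in $I$ are permuted by the first return map $\bar x$, and the return times of $x$ and $y$ are constant on them. Hence $(a_i)$ and $(b_i)$ are non-zero sequences with a period at most $s/2$. By \eqref{Greedy}, both $i_0>s/2$ and $i_0\le s/2$, a contradiction.

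So the group is primitive. It contains a cycle with at least three fixed points, so it contains $\AAA_n$ by \cite[Corollary~1.3]{Jones}. Only the third class can be split, and the lemma follows.
\end{proof}

Part (a) of the next result is the case $r=3$ of Theorem~\ref{Main}. The other two parts are needed for $r=4$.

\begin{prop}
\label{Triples}
For all sufficiently large $n$, a triple $(C_1,C_2,C_3)$ of classes of $\AAA_n$, or of $\SSS_n$, with integer genus $g$ is generating in each of the following cases.
\begin{enumerate}[\rm(a)]
\item $g\ge3$.
\item $g\ge2$, one class has at most two cycles, and the other two are not split.
\item $g\ge1$, $n$ is even, one class has type $(n-1,1)$, and the other two are not split.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose there is a sequence of counterexamples with $n\to\infty$, and let $\lambda_i$ be the type of $C_i$. Passing to a subsequence, we may fix the parity of $n$, which of (a)--(c) holds, which classes are split, and which types are hooks. We may also assume that the following converge after division by $n$: the genus, the index and the largest part of each $\lambda_i$, and the multiplicity of each integer $m$ in each $\lambda_i$. We call $m$ \emph{abundant} in $\lambda_i$ if this last limit is positive. We call $\lambda_i$ \emph{exceptional} if $\ind(\lambda_i)=o(n)$, or if it is a hook in which $1$ is abundant.

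Fix $\epsilon>0$, small compared with $1/C_0$ and with the finitely many positive limits used below. We will find a prime $p$, which is not a part of any $\lambda_i$, such that $k=n-p$ lies in $[\epsilon n,2\epsilon n]$ and there is a pattern of cost at most $g$. Theorem~\ref{Construction} then gives a contradiction.

Call $\nu_i\in\{0,1\}$ \emph{allowed} for $\lambda_i$ if either $C_i$ is split, or $\lambda_i$ is not exceptional and $\nu_i\equiv n\pmod2$. By Lemma~\ref{Long}, for large $n$ fewer than $\frac3{10}|\cP|$ primes of $\cP$ are then bad for $(\lambda_i,\nu_i)$. So given allowed $\nu_i$ for up to three indices $i$, we can choose $p\in\cP$, not a part of any $\lambda_i$, which is bad for none of them. For these $i$, conditions (1) and (2) for a pattern hold if
\begin{equation}
\label{Allowed}
y_i\mbox{ is a marked $(k-\nu_i)$-cycle,}
\end{equation}
where, if $\nu_i=1$, the fixed point is marked exactly when $\lambda_i$ has no part $1$. Note that $k-\nu_i$ is odd if $\nu_i\equiv n\pmod 2$ and even otherwise.

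\smallskip
\emph{Case 1: the part $1$ is abundant in some $\lambda_i$.}
If one type has index $o(n)$, the other two have $o(n)$ parts and are not exceptional. So if two types are exceptional, Lemma~\ref{Two cycles} applies. Otherwise, we can renumber so that $1$ is abundant in $\lambda_1$, while $\lambda_2$ and $\lambda_3$ are not exceptional. Take $\nu_2=\nu_3=\nu$, where $\nu\not\equiv n\pmod 2$ if $C_2$ and $C_3$ are both split, and $\nu\equiv n\pmod 2$ if not. Let $y_1=1$, with no marks, and let $y_2=y_3^{-1}$ be as in \eqref{Allowed}. The cost is at most $1+\nu$, and $\nu=0$ under (c). So the cost is at most $g$. If both classes are split, the cycles $y_2$ and $y_3$ have even length, as required.

\smallskip
From now on $1$ is not abundant in any $\lambda_i$, so no $\lambda_i$ is exceptional.

\smallskip
\emph{Case 2: $g/n$ has a positive limit.}
If at most one class is split, take all $\nu_i\equiv n\pmod 2$ and use $(\sigma,\sigma,\sigma^{-2})$, where $\sigma$ is a cycle of odd length $k-\nu_1$. If, say, $C_2$ and $C_3$ are split, take $\nu_1\equiv n$ and $\nu_2=\nu_3\not\equiv n\pmod 2$. A triple as in \eqref{Allowed} then exists by Theorem~\ref{Boccara}, and $y_2$ and $y_3$ have even length. Either way, the cost is at most $k/2+4\le g$.

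\smallskip
We may now assume $g=o(n)$, so $\sum\cyc(\lambda_i)=n-o(n)$. Let $m_i\geq 2$ be the least abundant part of $\lambda_i$, with $m_i=\infty$ if there is none, and assume $m_1\le m_2\le m_3$. Since $\cyc(\lambda_i)\le n/m_i+o(n)$, we have $\sum1/m_i\ge1$. In particular, $m_2$ is finite, so at most one class is split.

\smallskip
\emph{Case 3: $m_1=m_2=2$.}
Suppose (c) holds, so $\lambda_3=(n-1,1)$. Theorem~\ref{Boccara} gives a transitive triple $x_1,x_2,x_3$, and its group is doubly transitive. Each of $\lambda_1$ and $\lambda_2$ has $n/2-o(n)$ parts equal to $2$, and one of them has index greater than $n/2$. So $x_1^2$ or $x_2^2$ is a non-trivial element moving $o(n)$ points. By Bochert's theorem \cite[Theorem~5.4A]{DM}, a doubly transitive group not containing $\AAA_n$ has minimal degree at least $n/8$. Hence the triple is generating.

Under (a) or (b), choose $p$ as above for $\nu_3\equiv n\pmod 2$, and use the following types.
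$$\renewcommand{\arraystretch}{1.3}
\begin{array}{l|ccc|c}
&y_1&y_2&y_3&\mbox{cost}\\ \hline
n\mbox{ even}&(2^{(k-1)/2},\underline1)&(2^{(k-1)/2},\underline1)&(\underline k)&2\\
n\mbox{ odd, (a)}&(2^{k/2})&(2^{k/2-2},\underline3,\underline1)&(\underline{k-1},\underline1)&\le3\\
n\mbox{ odd, (b)}&(2^{k/2})&(2^{k/2-1},\underline1,\underline1)&(\underline k)&\le2
\end{array}$$
Underlined cycles are marked, except that when two cycles of $y_i$ are underlined, the last is left unmarked if $\lambda_i$ has a part $1$. Each row has genus $0$ and is realized by a transitive triple, by Theorem~\ref{Boccara}. The lists $E_1$ and $E_2$ are positive, or are admissible by Lemma~\ref{Short} with $m=2$ and $d\in\{1,3\}$. The list $E_3$ is admissible by \eqref{Allowed} in the first two rows. In the last row, $\lambda_3$ has at most two parts, neither equal to $p$, so $P(\lambda_3,k)=0$.

\smallskip
\emph{Case 4: $(m_1,m_2,m_3)$ is $(2,3,3)$, $(2,3,4)$, $(2,3,5)$, $(2,3,6)$, $(2,4,4)$, or $(3,3,3)$.}
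Every class has linearly many cycles, so (a) holds. Put $Q=12,24,60,6,4,3$ respectively. For every $t\ge1$, the triangle group with periods $m_1,m_2,m_3$ acts on $Qt$ points so that all cycles of the $i$th generator have length $m_i$. In the first three cases, take $t$ copies of the regular action; with no marks, the cost is $0$. In the last three, take the action on the cosets of a subgroup of index $t$ in the translation subgroup; this is one orbit of genus $1$, of cost $1$.

To adjust $k$ modulo $Q$, we add one orbit of size $j$, where
$$j\in\{0,1\}\ \mbox{ if }Q=3,4;\qquad j\in\{0,1,3,4\}\ \mbox{ if }Q=6,12,24;\qquad j\in\{0,1,3,4,5,8\}\ \mbox{ if }Q=60.$$
We can choose $j$ so that $n-j$ is prime to $Q$, since each of $\{0,4,8\}$ and $\{1,3,5\}$ consists of numbers which are distinct modulo $3$ and modulo $5$. Then choose a prime $p\equiv n-j\pmod Q$ in the required range, so $k=Qt+j$.

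If $j>0$, let $\sigma$ be a $j$-cycle. On the new orbit use $(\sigma,\sigma,\sigma^{-2})$ if $j$ is odd, and $(\sigma^{j/2},\sigma,\sigma^{j/2-1})$ if $j$ is $4$ or $8$. Mark the cycles of $y_i$ whose length is not $m_i$. Each $y_i$ has at most one marked cycle, and its length $j$ is not divisible by $m_i$. So Lemma~\ref{Short} shows that we have a pattern. For $j=1$ the new orbit has genus $0$ and three marks. For $j=3,4$ it has genus $1$ and at most two marks. For $j=5,8$ it has genus $2$ and two marks, and these values occur only when the other orbits cost nothing. The total cost is therefore at most $3$.
\end{proof}

\section{General tuples}

We now deduce Theorem~\ref{Main} by merging classes, in the manner of \cite{EKS}.

\begin{proof}
We may assume the $C_i$ are non-trivial and that the numbers $v_i=\ind(C_i)$ satisfy $v_1\le\cdots\le v_r$. Necessarily $r\ge3$, and the case $r=3$ is Proposition~\ref{Triples}(a). For $r\ge4$ we use induction. It suffices to find a class $D\subseteq C_1C_2$ such that $(D,C_3,\ldots,C_r)$ is generating. The indices of any such tuple have even sum.

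Suppose $C_1$ and $C_2$ are both split, so all $v_i\ge n-\sqrt n$. At most $n^{6\sqrt n}$ permutations have index at most $3\sqrt n$, while $|C_1C_2|\ge|C_1|\ge n!/(2n^{\sqrt n})$. So we can choose $D$ with $\ind(D)>3\sqrt n$, and induction applies.

Otherwise, $C_1C_2$ contains every cycle type occurring in the product of the corresponding $\SSS_n$-classes. If $v_1+v_2\le n-1$, then \cite[Lemma~4.2]{EKS} provides $D$ with $\ind(D)=v_1+v_2$, and induction applies again. So assume $v_1+v_2\ge n$. By Theorem~\ref{Boccara}, we can take $D$ of type $(n)$ or $(n-1,1)$, according to parity, unless $v_1+v_2=n$ and all the cycle lengths have a common factor. In that case both classes have type $(2^{n/2})$, and the regular action of a dihedral group gives $D$ of type $(n/2,n/2)$. In every case $\ind(D)\ge n-2$, and $v_i\ge n/2$ for $i\ge2$. If $r\ge5$, the new sum of indices is at least $5n/2-2\ge2n+4$, and we are done.

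If $r=4$, then $v_3+v_4\ge n+2$, so $(D,C_3,C_4)$ has genus $g\ge1$. If $g\ge3$, we use Proposition~\ref{Triples}(a). If not, then $v_3+v_4\le n+4$, so $v_3\le v_4\le n/2+4$ and neither $C_3$ nor $C_4$ is split. For $g=2$ we use part (b). If $g=1$, then $\ind(D)=n-2$ and $v_3+v_4=n+2$, which forces $v_i=n/2+1$ for all $i$. So $n$ is even, $D$ has type $(n-1,1)$, and part (c) applies.
\end{proof}

We turn to Theorem~\ref{Sharp}, which rests on a familiar fact about quadratic differentials in genus $2$.

\begin{proof}
Take three classes of type $(2^{n/2})$ and one of type $(6,2^{n/2-3})$. Their indices are $n/2$, $n/2$, $n/2$, and $n/2+2$. A transitive tuple with product $1$ in these classes gives a cover $f\colon Y\to\PP^1_{\CC}$ of genus $2$, branched over points $b_1,\ldots,b_4\in\CC$. The quadratic differential $(df)^2/\prod(f-b_i)$ has divisor $4P$, where $P$ is the point of ramification index $6$. In genus $2$, every holomorphic quadratic differential is a product of two holomorphic $1$-forms. Here both must have divisor $2P$, so they are proportional. Hence $\prod(f-b_i)$ is a square in $\CC(Y)$, and $f$ factors through a double cover of $\PP^1$. The tuple therefore generates an imprimitive group.
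\end{proof}

Finally, we prove Theorems~\ref{Covering} and~\ref{Normal}.

\begin{proof}
Theorem~\ref{Covering} is Theorem~\ref{Main} applied to $C$, $D$, and the class of $z^{-1}$. For its last assertion, note that $\ind(z)$ is at least half the number of points moved by $z$.

The number of permutations of index $v$ is the coefficient of $t^v$ in $\prod_{j<n}(1+jt)$, so it is at most $2^nn^v$. Each $W_i$ therefore contains a class $C_i$ with $n^{\ind(C_i)}\ge|W_i|/(n2^n)$. Under the hypothesis of Theorem~\ref{Normal}, this gives $\sum\ind(C_i)\ge(2+\epsilon-o(1))n$, and Theorem~\ref{Main} applies. On the other hand, let $m$ be the largest odd integer with $3(m-1)<2n-2$. The class of $m$-cycles has size $|\AAA_n|^{2/3+o(1)}$, and by \eqref{RH}, no three of its elements with product $1$ generate a transitive group.
\end{proof}

\end{document}
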